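# Local universality for products of many random matrices with independent entries

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $B$ be a product of $N$ independent $n\times n$ matrices with i.i.d. real or complex subgaussian entries. For $(\log n)^C\le N\le e^{n^c}$ we prove that, in the bulk and at the soft edge, the singular values of $B$ have the same local statistics as those of a Gaussian product, after an explicit fourth-cumulant shift. We assume no density, no symmetry, and no moment matching beyond the variance. This proves the universality conjecture of Akemann, Burda and Kieburg for i.i.d. factors in this range. We also determine the individual Lyapunov exponents to within $n^{-3/2+o(1)}$, far below their spacing.

## 1. Results

Let $\mathbb F=\mathbb R$ ($\beta=1$) or $\mathbb F=\mathbb C$ ($\beta=2$). Let $\xi$ be an $\mathbb F$-valued random variable with
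$$\mathbb E\xi=0,\qquad \mathbb E|\xi|^2=1,\qquad \mathbb Ee^{|\xi|^2/K}\le2,$$
and with $\mathbb E\xi^2=0$ in the complex case. Let $A_1,A_2,\dots$ be independent $n\times n$ matrices whose entries are i.i.d. copies of $\xi/\sqrt n$. Put $B=A_N\cdots A_1$, with singular values $\sigma_1\ge\dots\ge\sigma_n$, and write $\lambda_k=\sigma_k^2$. A tilde marks the same objects for a standard Gaussian $\tilde\xi$. Set
$$\kappa=\mathbb E|\xi|^4-\mathbb E|\tilde\xi|^4 .$$

### Previous work

For Gaussian entries, Newman [N] and Forrester [F] computed the Lyapunov exponents $\lim_{N\to\infty} N^{-1}\log\sigma_k$. They equal
$$\mu_k=\tfrac12\,\mathbb E\log\frac{\chi^2_{\beta(n-k+1)}}{\beta n}.$$
For complex Gaussian entries, Akemann, Burda and Kieburg [ABK] and Liu, Wang and Wang [LWW] found a transition in the local statistics. These are of sine and Airy type when $N\ll n$, of a new critical type when $N\asymp n$, and Gaussian when $N\gg n$. It is conjectured in [ABK] that the statistics are universal. Ahn [A] proved universality at the critical edge for unitarily invariant factors.

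For general i.i.d. entries the following was known.

- Nguyen [Ng] proved concentration of the top two finite-time exponents at scale $O(1/n)$, allowing discrete entries. He noted that this does not separate them.
- Isopi and Newman [IN] and Hanin and Jiang [HJ] proved the global law for bounded densities. Local universality is stated as open in [HJ].
- Hanin and Nica [HN] found the law of $\|Bu\|$ for a fixed vector $u$. Akemann, Götze and Neuschel [AGN] computed the averaged characteristic polynomial.
- Drogin [D] obtained lower bounds of order $1/n$ on Lyapunov gaps for smooth densities.

### New results

In the bulk, consecutive points $\log\lambda_k$ are at distance of order $N/n$. Put $m=\min(N,n)$ and
$$\mathcal N(x)=\#\{k:\log\lambda_k>x\},\qquad w(x)=(1-e^{x/N})_+,\qquad s(x)=\kappa\, w(x)\,N/n .$$

**Theorem 1 (local universality).** Fix $K$, $\delta\in(0,1)$ and $r\in\mathbb N$. There are $c,C>0$ such that the following holds when $n\ge C$ and $(\log n)^C\le N\le e^{n^c}$. Let $\omega=m^{-c}N/n$. For any $x_1,\dots,x_r\ge N\log\delta$ there is a coupling of $B$ and $\tilde B$ under which, with probability at least $1-m^{-c}$,
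$$\tilde{\mathcal N}(x_\alpha+\omega)\le\mathcal N\big(x_\alpha-s(x_\alpha)\big)\le\tilde{\mathcal N}(x_\alpha-\omega)\qquad(1\le\alpha\le r).$$

The condition $x\ge N\log\delta$ corresponds to indices $k\le(1-\delta)n$. The comparison involves no averaging over the location or the index.

**Theorem 2 (individual exponents).** Fix $K$ and $\delta$, and put
$$\hat\mu_k=\mu_k-\frac{\kappa k}{2n^2}.$$
There are $c,C>0$ such that the following hold for $n\ge C$ and indices at most $(1-\delta)n$.

(a) Let $N\ge1$ and $(\log n)^2\le\ell\le n^c$. With probability at least $1-Ne^{-c\ell}$, for all such $k$,
$$\big|N^{-1}\log\sigma_k-\hat\mu_k\big|\le\ell^C\big(N^{-1}+(nN)^{-1/2}+n^{-3/2}\big).$$

(b) Fix $\varepsilon>0$ and let $n\to\infty$ with $n^{1+\varepsilon}\le N\le n^{2-\varepsilon}$. For any fixed number of distinct indices, the variables $\sqrt{2\beta(n-k)/N}\,(\log\sigma_k-N\hat\mu_k)$ converge to independent standard Gaussians.

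(c) If $\xi$ has a bounded density, the Lyapunov exponents satisfy
$$\gamma_k=\hat\mu_k+O\big(n^{-3/2}\log^Cn\big),\qquad\text{so that}\qquad\gamma_k-\gamma_{k+1}=\frac{1+o(1)}{2(n-k)} .$$
Here the constants also depend on the density bound.

The shift cannot be dropped. For $\pm1$ entries it moves the middle exponent by half a spacing.

**Corollary 3.** Let $n\to\infty$ with $N$ as in Theorem 1. Let $x_n\ge N\log\delta$, and let $h_n>0$ satisfy $N/n=O(h_n)$ and $h_n=o(N)$. Suppose that the points $(\log\tilde\lambda_k-x_n)/h_n$ converge in law, either as a point process or along a sequence of indices $k=k_n$. Then $(\log\lambda_k-x_n+s(x_n))/h_n$ have the same limit.

In particular, for complex $\xi$ the limit laws of [LWW, Theorems 1.1–1.3] hold as follows.

1. If $N/n\to0$, then $2^{1/3}(n/N)^{2/3}\big(\log\lambda_1-\log\frac{(N+1)^{N+1}}{N^N}\big)$ converges to the GUE Tracy–Widom law. At the bulk points treated in [LWW], the limit is the sine process.
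2. If $N/n\to\tau\in(0,\infty)$, the points $\log\lambda_k-\log n+\tau/2$ converge to the determinantal process with the critical kernel $K_{\rm crit}(\cdot,\cdot\,;\tau)$ of [LWW].
3. If $N/n\to\infty$ and $N\le n^{2-\varepsilon}$, then $\sqrt{n/N}\,(\log\lambda_1-2N\mu_1-\log n)$ converges to a standard Gaussian.

We do not treat the hard edge $k/n\to1$. Theorem 1 also leaves open the range $N<(\log n)^C$.

### Method

A Gaussian factor can be moved from the left end of a product to the right end without changing the law of the singular values (compare the weak commutation relation of [IK]). So we can make all the factors Gaussian while only ever replacing the *leftmost* one. We show that one replacement, combined with a rescaling, changes local statistics by $o(1/N)$. This is a Green function comparison in the spirit of [TV, EYY]. The gain comes from the small density of the points $\log\lambda_k$. We prove the required resolvent bounds by a row-by-row version of the random characteristics of [vSW].

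## 2. Preliminaries

Constants depend only on $K,\delta,r$, and $n$ is large. We may assume that $\xi$ has a density: replace it by $\sqrt{1-\epsilon}\,\xi+\sqrt\epsilon\,\tilde\xi$ and let $\epsilon\to0$ with $n,N$ fixed. All factors are then almost surely invertible.

We write $\langle J\rangle=n^{-1}\operatorname{Tr}J$ and $\operatorname{Im}J=(J-J^*)/2i$. The operator, Hilbert–Schmidt and trace norms are $\|\cdot\|$, $\|\cdot\|_{HS}$ and $\|\cdot\|_1$. Let $\mathbf 1=n^{-1/2}(1,\dots,1)$. Let $\mathcal U$ consist of $\mathbf 1$ and the $O(n^2)$ unit vectors needed to recover matrix entries by polarization.

Let $(\log n)^2\le\ell\le n^c$. "With high probability" (w.h.p.) means with probability at least $1-e^{-c\ell}$. We write $X\prec Y$, or $X=O_\prec(Y)$, if $|X|\le\ell^CY$ w.h.p. Union bounds over $n^{O(1)}$ events are used without comment.

Call an $n\times n$ matrix *admissible* if its rows $a_i^*$ are independent and row $i$ consists of i.i.d. copies of either $\sqrt{\rho_i/n}\,\xi$ or $\sqrt{\rho_i/n}\,\tilde\xi$, with deterministic $\rho_i=1+O(1/n)$. For such a row and deterministic $y,J,J'$,
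$$\|y^*a\|_{L^p}\le C\sqrt{p/n}\,\|y\|,\qquad \|a^*Ja-\mathbb Ea^*Ja\|_{L^p}\le Cp\,\|J\|_{HS}/n,\tag{2.1}$$
$$|\operatorname{Cov}(a^*Ja,a^*J'a)|\le C\|J\|_1\|J'\|/n^2.\tag{2.2}$$
Here (2.1) is the subgaussian bound together with the Hanson–Wright inequality [RV], and (2.2) follows by expanding.

Truncation and Azuma's inequality give the following.

**(M)** Let $X_1,\dots,X_L$ be adapted. Suppose that, conditionally on the past, $\mathbb E|X_i|^2\le n^C$ and $X_i\prec\varsigma_i$, with deterministic $\varsigma_i\ge n^{-C}$. Then, with probability at least $1-Le^{-c\ell}$,
$$\Big|\sum_i\big(X_i-\mathbb E[X_i\mid\text{past}]\big)\Big|\le\ell^C\Big(\sum_i\varsigma_i^2\Big)^{1/2}.$$

**Lemma 4.** Let $A'$ consist of $p$ rows of an admissible matrix. Let $V\subset\mathbb F^n$ be a deterministic subspace with $\dim V\le p-\delta n$. With probability at least $1-e^{-cn}$, we have $\|A'\|\le C$, and $\|A'x\|\ge c\|x\|$ on $V$.

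*Proof.* This is the net argument of [LPRT]. The norm bound is standard. For a fixed unit vector $x$, the Paley–Zygmund and Chernoff inequalities give $\mathbb P(\|A'x\|\le c_1)\le e^{-c_1n}$. For small $c_2$, a net therefore handles all unit vectors within distance $c_2$ of a $c_2n$-sparse vector.

Any other unit vector has a part of norm at least $c_2$ whose coordinates are at most $(c_2n)^{-1/2}$. The Berry–Esseen theorem in $\mathbb R^\beta$ gives $\mathbb P(\sqrt n|a_i^*x|\le\epsilon)\le C(\epsilon^\beta+n^{-1/2})$. If $\|A'x\|\le\epsilon$, then all but $\delta n/2$ rows satisfy $\sqrt n|a_i^*x|\le\epsilon\sqrt{2/\delta}$. For fixed $\epsilon$ and large $n$, this has probability at most $2^n(C\epsilon)^{\beta(p-\delta n/2)}$. The vectors of this kind in $V$ have an $\epsilon/C$-net of size $(C/\epsilon)^{\beta(p-\delta n)}$. Take $\epsilon$ small. ∎

## 3. Multiplying by one factor

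For $H>0$ and $\operatorname{Im}z>0$ put $P_H(z)=H(H-z)^{-1}$. Given a positive definite matrix $\Sigma$ over $\mathbb F$ and an admissible $A$, put
$$H=A\Sigma A^*,\qquad G(z)=(A^*A-z\Sigma^{-1})^{-1}.$$
Then $P_H(z)=AG(z)A^*$. Define $G'(z)$ like $G(z)$, with one prescribed row of $A$ deleted.

**Lemma 5.** Let $\Sigma$ and $\zeta$ be deterministic, with $\operatorname{Im}\zeta>0$. Set
$$w=\langle P_\Sigma(\zeta)\rangle,\quad b=1-w,\quad\theta=-\arg b,\quad z=b\zeta,\quad\eta=\arg\zeta-\theta,\quad\psi^2=\frac{\eta+\theta}{n\eta}.$$
Assume $|b|\ge\delta$, $\eta>0$ and $n\eta(\eta+\theta)\ge\ell^{C_1}$, where $C_1$ is a large constant. Let $u,v$ be deterministic unit vectors.

(a) $\langle G'(z)\rangle-w/b\prec(n\eta)^{-1}$.

(b) $v^*P_H(z)v-w\prec\psi$. If $u^*P_\Sigma(\zeta)u$ is $O(1)$ and has imaginary part $O(\eta+\theta)$, then both $u^*G(z)u$ and $u^*G'(z)u$ equal $b^{-1}u^*P_\Sigma(\zeta)u+O_\prec(\psi)$.

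(c) Suppose $\theta=O(\eta)$, and let $d=(\theta+(n\eta)^{-1})/\sin\eta$. Then
$$n\big(\langle P_H(z)\rangle-w\big)=\sum_{i=1}^nX_i+O_\prec(d/\eta).$$
The $X_i$ are martingale differences for the filtration by rows, and satisfy the hypotheses of (M) with $\varsigma_i=\sqrt{d/n}\,/\eta$.

*Proof.* The powers of $\ell$ hidden in $\prec$ will not depend on $C_1$.

**Step 1: interpolation.** Take the deleted row to be the last. Put $D=z\Sigma^{-1}$, $W_i=\sum_{j\le i}a_ja_j^*$, $\tau_i=1-i/n$ and
$$G_i=(W_i+\tau_ib-D)^{-1},\quad\hat G_i=(W_{i-1}+\tau_ib-D)^{-1},\quad\eta_i=\eta+\tau_i\theta,\quad\psi_i^2=\frac{\eta+\theta}{n\eta_i}.$$
Then $G_0=P_\Sigma(\zeta)/b$, $G_n=G(z)$ and $\hat G_n=G'(z)$. The resolvent identity and the Sherman–Morrison formula give
$$G_i-G_{i-1}=\hat G_i\Delta_i\hat G_i,\qquad\Delta_i=\frac bn-\frac{a_ia_i^*}{1+q_i}-\frac{b^2}{n^2}G_{i-1},\qquad q_i=a_i^*\hat G_ia_i.\tag{3.1}$$
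We have $\psi_i^2/\pi\le(n\eta_i)^{-1}\le\psi_i\le\psi\le\ell^{-C_1/2}(\eta+\theta)$. Comparison with an integral gives
$$\sum_{j\le n}\psi_j^2\le C\log n,\qquad\sum_{j\le i}\psi_j^2\eta_j^{-p}\le C\eta_i^{-p}\quad(p=1,2).\tag{3.2}$$

**Step 2: norm bounds.** Taking the imaginary part of $-b/\zeta=\langle(\Sigma-\zeta)^{-1}\rangle$ gives
$$|\zeta|^2\langle|\Sigma-\zeta|^{-2}\rangle=|b|\,\frac{\sin(\eta+2\theta)}{\sin(\eta+\theta)}.$$
Hence $\eta+2\theta<\pi$, and the right side is at most $2|b|$. Cauchy–Schwarz then gives $|b|\le2$. If a fraction $p_0$ of the eigenvalues of $\Sigma$ is at most $(1+2/\delta)|\zeta|$, it also gives $\delta\le|b|\le\delta/2+2\sqrt{p_0}$. So $|D|\ge c$ on a spectral subspace of dimension at least $cn$.

We deduce that w.h.p.
$$W_{i-1}+\tau_i+|D|\ge c\qquad(1\le i\le n).\tag{3.3}$$
This is trivial if $\tau_i$ exceeds a small constant. Otherwise apply Lemma 4 to the orthogonal complement of that spectral subspace. A unit vector is then either close to the complement, where $W_{i-1}$ gives the bound, or has a component of size $c$ on which $|D|\ge c$.

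Suppose (3.3) holds at $i$. Let $R=(W+\tau b-D)^{-1}$ be any of $G_{i-1},\hat G_i,G_i$. Then
$$-\operatorname{Im}(e^{-i\eta/2}R^{-1})=\sin\tfrac\eta2\,(W+|D|)+\tau|b|\sin(\theta+\tfrac\eta2)\ge c(\eta_i+\eta|D|).$$
Consequently $\|R\|\le C/\eta_i$ and
$$R^*(\eta_i+\eta|D|)R\le C\operatorname{Im}(e^{i\eta/2}R),\qquad R^*(\sin\eta\,|D|+\tau|b|\sin\theta)R=\operatorname{Im}R.\tag{3.4}$$
Both relations also hold with $R$ and $R^*$ exchanged on the left. Moreover $\hat G_i=(1-bG_{i-1}/n)^{-1}G_{i-1}$, and the first factor has norm at most $2$. Thus, if $y^*G_{i-1}y$ is $O(1)$ with imaginary part $O(\eta+\theta)$, then
$$\|Ry\|+\|R^*y\|\le C\sqrt n\,\psi_i\qquad(R=G_{i-1},\hat G_i).\tag{3.5}$$
Finally, $(1+q_i)^{-1}=1-a_i^*G_ia_i$ has polynomially bounded moments. Exceptional events therefore contribute negligibly to the conditional expectations below.

**Step 3: proof of (a).** Put $e_i=\langle G_i\rangle-w/b$, so that $e_0=0$. Stop before step $i$ if (3.3) fails at $i$ or if $|e_{i-1}|>(\eta+\theta)/\log n$. Before stopping, the trace version of (3.5) gives
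$$\|\hat G_i\|_{HS}\le Cn\psi_i,\qquad\langle\hat G_i-G_{i-1}\rangle=O(\psi_i^2).$$
Write $1+q_i=1/b_i+Z$, where $1/b_i=1/b+e_{i-1}$. Conditionally on the past, $\mathbb EZ=O(\psi_i^2)$ and $\|Z\|_{L^p}\le Cp\psi_i$.

Let $J$ be determined by the past. Insert $(1+q_i)^{-1}=b_i-b_i^2Z+O(|Z|^2)$ in (3.1), and use (2.1), (2.2) and $b-b_i=bb_ie_{i-1}$. This gives
$$\mathbb E[\operatorname{Tr}J\Delta_i\mid\text{past}]=bb_i\langle J\rangle e_{i-1}+O\Big(\frac{\|J\|_1}{n^2\eta_i}\Big),\tag{3.6}$$
$$\operatorname{Tr}J\Delta_i-\mathbb E[\operatorname{Tr}J\Delta_i\mid\text{past}]\prec|\langle J\rangle|\psi_i+\|J\|_{HS}/n.\tag{3.7}$$

Take $J=\hat G_i^2$, for which $\operatorname{Tr}J\Delta_i=n(e_i-e_{i-1})$. The error in (3.6) is $O(\psi_i^2/\eta_i)$, and the right side of (3.7) is $O(\psi_i/\eta_i)$. By (M) and (3.2), w.h.p. up to the stopping time,
$$|e_i|\le\frac{\ell^C}{n\eta_i}+\sum_{j\le i}\Lambda_j|e_{j-1}|,\qquad\Lambda_j=\frac{|bb_j\langle\hat G_j^2\rangle|}n\le C\psi_j^2 .$$

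The indices with $\tau_j\theta\le\eta$ contribute $O(1)$ to $\sum\Lambda_j$, since there are at most $1+n\min(1,\eta/\theta)$ of them. For any other index we have $\theta>\eta$, so
$$\operatorname{Im}\langle\hat G_j\rangle\le(1+C/\log n)\sin\theta/|b|.$$
The second relation in (3.4) then gives $\Lambda_j\le(1+C/\log n)/(n\tau_j)$. Therefore
$$\sum_{p<j\le i}\Lambda_j\le\log(\eta_p/\eta_i)+C .$$
The discrete Gronwall inequality yields
$$e_i\prec(n\eta_i)^{-1}.\tag{3.8}$$
For large $C_1$ this is below the stopping threshold, so w.h.p. we never stop. This proves (a). From now on we also stop if the bound in (3.8) fails.

**Step 4: proof of (c).** We have $w=1+\langle DG_0\rangle$ and $\langle P_H(z)\rangle=1+\langle DG_n\rangle$. So the left side of (c) is $\sum_i\operatorname{Tr}J_i\Delta_i$, where $J_i=\hat G_iD\hat G_i$. By (3.4) and (3.8), $\|J_i\|_1\le\ell^Cnd$ and $\|J_i\|\le C\eta^{-2}$. Hence
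$$\sqrt n\,|\langle J_i\rangle|\le\|J_i\|_{HS}\le\ell^C\sqrt{nd}/\eta .$$
Here $\psi_i\le Cn^{-1/2}$, so (c) follows from (3.6)–(3.8).

**Step 5: proof of (b).** Allow $u=0$ or $v=0$. Put
$$y_i=u+\sum_{j\le i}v_ja_j,\qquad f_i=y_i^*G_iy_i-u^*G_0u-w\sum_{j\le i}|v_j|^2 .$$
Stop also when $|f_i|>\eta+\theta$. Before stopping, (3.5) applies to $y=y_{i-1}$. So $Y=y^*\hat G_ia_i$ and $Y'=a_i^*\hat G_iy$ are $O_\prec(\psi_i)$. Also $(1+q_i)^{-1}=b+O_\prec(\psi_i)$. By (3.1),
$$\begin{aligned}f_i-f_{i-1}&=y^*\hat G_i\Delta_i\hat G_iy+\frac{v_iY+\bar v_iY'+|v_i|^2q_i}{1+q_i}-w|v_i|^2\\&=b\big(\mathbb E[YY'\mid\text{past}]-YY'+v_iY+\bar v_iY'\big)+O_\prec\big(\psi_i^3+|v_i|^2\psi_i\big).\end{aligned}$$
The first term is a martingale difference of size $O_\prec(\psi_i^2+|v_i|\psi_i)$. By (M) and (3.2), $f_i\prec\psi$, so w.h.p. we never stop.

Taking $u=0$ gives the first claim, because $y_n=A^*v$. Taking $v=0$ gives the second, using $u^*(\hat G_n-G_{n-1})u=O(\psi^2)$. ∎

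## 4. Replacing one row

Let $a$ and $\tilde a$ have i.i.d. entries distributed as $\xi/\sqrt n$ and $\tilde\xi/\sqrt n$. Let $n^{-1/2}\le\Psi\le1/10$. For $\alpha\le r$, let $w_\alpha\in[0,1-\delta]$ and set
$$g_\alpha=\frac{w_\alpha}{1-w_\alpha},\qquad\rho_\alpha=e^{-\kappa w_\alpha/n}.$$
Let $T_\alpha$ and $S_\alpha\ge0$ be deterministic Hermitian matrices with all entries bounded by $\Psi$, and with $\mathbf 1^*S_\alpha\mathbf 1\le\Psi$. Put
$$\phi_\alpha(a)=\phi\big(1+a^*(g_\alpha+T_\alpha)a,\ a^*S_\alpha a\big),$$
where $\phi(y,s)$ is either $\arg(y+is)$ or $\log(1+s/y)$. In the second case assume $g_\alpha+T_\alpha\ge0$.

**Lemma 6.** If $F:\mathbb R^r\to\mathbb R$ and its derivatives up to order $8$ are $O(1)$, then
$$\Big|\mathbb EF\big((\phi_\alpha(a))_\alpha\big)-\mathbb EF\big((\phi_\alpha(\sqrt{\rho_\alpha}\,\tilde a))_\alpha\big)\Big|\le\frac{C\Psi}n\Big(\max_\alpha\langle S_\alpha\rangle+\frac1n\Big)+Ce^{-c/\Psi}.$$

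*Proof.* Put $x=\|a\|^2$, $s_\alpha=a^*S_\alpha a$ and $t_\alpha=a^*T_\alpha a$. By (2.1), the numbers $|x-1|,s_\alpha,|t_\alpha|$ are at most $1/4$ outside an event of probability $Ce^{-c/\Psi}$. Both choices of $\phi$ satisfy $\phi(y,0)=0$ and $\partial_s\phi(y,0)=1/y$ for $y>0$. On this box, Taylor's formula therefore gives
$$F\big((\phi_\alpha(a))_\alpha\big)=F(0)+\sum_\alpha\partial_\alpha F(0)\,\frac{s_\alpha}{1+g_\alpha x}+\sum_{\alpha,\alpha'}s_\alpha\big(s_{\alpha'}h_{\alpha\alpha'}+t_{\alpha'}h'_{\alpha\alpha'}\big).\tag{4.1}$$
The coefficients $h,h'$ are functions of $(x,s,t)$, which we extend to functions with bounded $C^6$ norm. Using (4.1) everywhere costs $Ce^{-c/\Psi}$.

With the scalings $\rho_\alpha$, the fraction in (4.1) becomes $\rho_\alpha s_\alpha/(1+g_\alpha\rho_\alpha x)$, and $h,h'$ change by $O(1/n)$. The latter change costs $O(\Psi\langle S_\alpha\rangle/n)$. We now drop the subscripts.

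**The linear terms.** By exchangeability,
$$\mathbb E\frac{a^*Sa}{1+gx}=\langle S\rangle\,\mathbb E\frac x{1+gx}+\Big(\sum_{j\ne k}S_{jk}\Big)\mathbb E\frac{\bar a_1a_2}{1+gx}.$$
Since $a_1,a_2$ are centered, in the last expectation we may replace $(1+gx)^{-1}$ by its mixed second difference in $|a_1|^2$ and $|a_2|^2$. That difference is $O(|a_1a_2|^2)$, so the expectation is $O(n^{-3})$. Its coefficient is $n\mathbf 1^*S\mathbf 1-\operatorname{Tr}S=O(n\Psi)$. The same bounds hold for $\sqrt\rho\,\tilde a$.

For the first term, $\operatorname{Var}x-\operatorname{Var}\tilde x=\kappa/n$. Expanding at $x=1$ gives
$$\mathbb E\frac x{1+gx}-\mathbb E\frac{\rho\tilde x}{1+g\rho\tilde x}=-\frac{\kappa g}{n(1+g)^3}-\frac{\rho-1}{(1+g)^2}+O(n^{-3/2})=O(n^{-3/2}),$$
by the choice of $\rho$.

**The remaining terms.** Each has the form $f(a)=(a^*Sa)(a^*Ta)h$, where $T$ has entries bounded by $\Psi$. This function is even in $a$.

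Let $\partial_j$ stand for any real partial derivative in the coordinate $a_j$. Let $\|\cdot\|_*$ be the supremum of $L^2$ norms over hybrid vectors, whose $j$-th coordinate is a deterministic multiple in $[0,1]$ of $a_j$ or of $\tilde a_j$. We claim that
$$|\mathbb Ef(a)-\mathbb Ef(\tilde a)|\le\frac C{n^2}\sum_j\|\partial_j^4f\|_*+\frac C{n^3}\sum_{j\ne k}\|\partial_j^3\partial_k^3f\|_*.\tag{4.2}$$
To see this, replace the coordinates one at a time and expand at $a_j=0$. Terms of order at most two cancel, and the fourth-order remainders give the first sum. The third-order term is $O(n^{-3/2})$ times the mean of $\partial_j^3f$ at a hybrid vector with $a_j=0$. Since $\partial_j^3f$ is odd, this mean vanishes when all other coordinates are Gaussian. Making them Gaussian costs $Cn^{-3/2}\sum_{k\ne j}\|\partial_k^3\partial_j^3f\|_*$. This proves (4.2).

Now fix $j,k$ and take any number of derivatives in these coordinates, possibly none. At hybrid vectors, and in any fixed $L^p$, (2.1) gives the following bounds.

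- The derivatives of $a^*Ta$ are $O(\Psi)$.
- The derivatives of $h$ up to order six are $O(1)$.
- The derivatives of $a^*Sa$ are $O(\langle S\rangle+S_{jj}+S_{kk})$, because $|S_{jl}|^2\le S_{jj}S_{ll}$.

By the Leibniz rule and Hölder's inequality, (4.2) is at most $C\Psi\langle S\rangle/n$. ∎

## 5. Proof of Theorem 2

**Reduction to a QR process.** Let $Q_0$ be an independent Haar orthogonal or unitary matrix. Define QR decompositions $A_tQ_{t-1}=Q_tR_t$, and set $Y_{t,k}=\log|(R_t)_{kk}|^2$. We first show, following the idea of [DDH], that
$$\log\lambda_k=\sum_{t\le N}Y_{t,k}+O_\prec(1).\tag{5.1}$$

The sum equals $2\log d_k$, where $d_k$ is the distance from column $k$ of $BQ_0$ to the span of the earlier columns. Conditionally on $B$, we may replace $BQ_0$ by $\operatorname{diag}(\sigma_j)O$ with $O$ Haar. Then $d_k\ge\sigma_k\,\sigma_{\min}(O_{[1,k]^2})$. Applying the same argument to the inverse adjoint, with the columns in reverse order, gives $d_k^{-1}\ge\sigma_k^{-1}\sigma_{\min}(O_{[k,n]^2})$.

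Any $j$ columns of $O$ can be written as $Z(Z^*Z)^{-1/2}$ with $Z$ an $n\times j$ Gaussian matrix. So a square corner of $O$ has least singular value at least $e^{-\ell}$ w.h.p. This proves (5.1). For fixed $n$, the error in (5.1) is also tight uniformly in $N$.

**One step.** Condition on $Q_{t-1}$. Let $U_k$ be its first $k$ columns, and put $\Pi_k=U_kU_k^*$. For an admissible $A$ put
$$G^{[k]}=U_k(U_k^*A^*AU_k)^{-1}U_k^*.$$
Apply Lemma 5(b) with $\zeta=i$ and $\Sigma=L\Pi_k+L^{-1}(1-\Pi_k)$, and let $L\to\infty$. Then $b\to1-k/n$, $\eta\to\pi/2$ and $G(z)\to G^{[k]}$. Hence
$$u^*G^{[k]}u=\frac{u^*\Pi_ku}{1-k/n}+O_\prec(n^{-1/2}),\qquad v^*AG^{[k]}A^*v=\frac kn+O_\prec(n^{-1/2}).\tag{5.2}$$
The first estimate also holds with one row deleted.

If $u$ is column $k$ of $Q_{t-1}$ and $A=A_t$, then $u^*G^{[k]}u=e^{-Y_{t,k}}$. So
$$Y_{t,k}=\log(1-k/n)+O_\prec(n^{-1/2}).\tag{5.3}$$
Call a frame *flat* if $|u^*\Pi_ku-k/n|\le\ell^Cn^{-1/2}$ for all $u\in\mathcal U$ and $k\le(1-\delta)n$. The matrix $AG^{[k]}A^*$ is the projection $\Pi_k$ of the next frame. By (5.2), $Q_t$ is flat w.h.p. for each $t\ge1$.

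Suppose $Q_{t-1}$ is flat, and use primes for deletion of a row $a^*$. Since $e^{Y_{t,k}}$ is the ratio of the Gram determinants of $AU_k$ and $AU_{k-1}$,
$$Y_{t,k}=Y'_{t,k}+\log\frac{1+a^*G'^{[k]}a}{1+a^*G'^{[k-1]}a}.$$
Put $S=G'^{[k]}-G'^{[k-1]}$ and $T=G'^{[k-1]}-k/(n-k)$. The matrix $S$ is nonnegative of rank one, so Lemma 4 gives $\langle S\rangle\le C/n$ w.h.p. By (5.2) and flatness, the hypotheses of Lemma 6 hold w.h.p., with $w=k/n$ and $\Psi=\ell^Cn^{-1/2}$.

Replace the $n$ rows in turn. All intermediate matrices are admissible, so
$$\mathbb E\big[F\big((Y_{t,k_\alpha})_\alpha\big)\mid Q_{t-1}\big]=\mathbb EF\big((\tilde Y_{k_\alpha}-\kappa k_\alpha/n^2)_\alpha\big)+O(\ell^Cn^{-3/2}).\tag{5.4}$$
By the Bartlett decomposition, the $\tilde Y_k$ are independent and distributed as $\log(\chi^2_{\beta(n-k+1)}/\beta n)$. They have mean $2\mu_k$ and variance $(2+o(1))/(\beta(n-k))$.

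**Conclusion.** Choose a bounded smooth $F$ equal to the identity on $[\log\delta-1,1]$. Combining (5.1), (5.3), (5.4) and (M) proves (a). The step $t=1$ is covered by (5.3).

Applied to products of two such functions, (5.4) shows that the conditional covariances agree with the Gaussian ones up to $o(1/n)$. The increments are $O_\prec(n^{-1/2})$. In the range of (b), with $\ell=(\log n)^2$, the centering error $\ell^C(1+Nn^{-3/2})$ is $o(\sqrt{N/n})$. The martingale central limit theorem gives (b).

For (c), a bounded density implies $\mathbb E\log^2\|A_1^{\pm1}\|\le n^C$. So $Y_{t,k}$ has conditional second moment at most $n^C$, and the cutoff and the non-flat frames contribute negligibly. Fix $n$ and take $\ell=(\log n)^2$. Then
$$\limsup_{N\to\infty}\mathbb E\Big|\frac1N\sum_{t\le N}Y_{t,k}-2\hat\mu_k\Big|\le\ell^Cn^{-3/2}.$$
By (5.1) the average tends to $2\gamma_k$ in probability. This proves (c). ∎

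The same proof applies when some of the factors are Gaussian. For such mixed products and $N\le n^2$, it gives
$$\log\lambda_k=N\log(1-k/n)+O_\prec(1+N/n)\qquad(k\le(1-\delta)n).\tag{5.5}$$

## 6. The resolvent of a long product

From now on $\ell=(\log n)^2$, unless stated otherwise.

**Proposition 7.** Let $(\log n)^2\le N\le n^2$. Let $X$ be a product of $N-1$ independent factors, each distributed as $A_1$ or $\tilde A_1$. Form $G'$ from $\Sigma=XX^*$ and an independent admissible $A$. Let $x\ge N\log\delta$, $0<\nu\le m/n$ and $z=e^{x+i\nu}$. For every deterministic unit vector $u$,
$$\operatorname{Im}\langle G'(z)\rangle\prec\frac1{n\nu},\qquad u^*G'(z)u-\frac{w(x)}{1-w(x)}\prec\frac{\sqrt N}{n\nu}.$$

*Proof.* Write $X=X_{N-1}\cdots X_1$, $H_0=I$ and $H_t=X_tH_{t-1}X_t^*$. Let $M=\ell^{C_2}$ with $C_2$ large.

The functions $\langle G'(\cdot)\rangle$ and $u^*G'(\cdot)u$ map the upper half-plane to itself. For any such function $f$, the Schwarz–Pick lemma gives
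$$|f(z)-f(z')|\le\Big(1+\frac{|z-z'|^2}{\operatorname{Im}z\,\operatorname{Im}z'}\Big)\operatorname{Im}f(z').\tag{6.1}$$
We estimate $G'$ at a convenient point $z_N$ and then use (6.1).

**Case 1: $N\le n/M$.**

*A deterministic trajectory.* The Fuss–Catalan law $\pi_N$ is the probability measure on $[0,\infty)$ whose moment series satisfies $\mathcal M(y)=1+y\mathcal M(y)^{N+1}$; see [PZ]. For $z^\circ=e^{x+i\eta}$ put
$$w^\circ=\int\frac{\lambda\,d\pi_N(\lambda)}{\lambda-z^\circ},\qquad b^\circ=1-w^\circ,\qquad\theta=-\arg b^\circ>0 .$$
Then $(b^\circ)^{N+1}=-z^\circ w^\circ$. Continuing arguments from the negative axis gives
$$\varphi:=\eta+(N+1)\theta=\pi-\arg w^\circ<\pi .$$
So $\theta\le\pi/N$. The sine rule gives $|b^\circ|=\sin\varphi/\sin(\varphi-\theta)\le1+1/N$. The equation $|b^\circ|^{N+1}=e^x|1-b^\circ|$ implies $|b^\circ|\ge\min(\delta,1/2)$, and also
$$w^\circ=w(x)+O(N^{-1}\log N).\tag{6.2}$$
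Indeed, if $|w^\circ|\ge1/N$, take logarithms. If $|w^\circ|<1/N$, the equation forces $x\ge0$.

Put $\theta_*=\theta+\eta/N$. By continuity we can choose $0<\eta\le\sqrt{MN/n}\le1$ such that
$$n\eta\theta_*=M .$$
Since $\theta_*\le C/N$, we have $\eta\ge N/n\ge\nu$.

Define $z_t^\circ=z^\circ(b^\circ)^{t-N}$, whose argument is $\eta_t=\eta+(N-t)\theta$. Then $\langle P_I(z_0^\circ)\rangle=w^\circ$, and
$$\eta_t\ge\max\big(\eta,(N-t)\theta_*\big),\qquad\pi-\eta_t\ge c(t+1)\theta_* .\tag{6.3}$$
The second bound holds because $\pi-\eta_t$ is affine in $t$, positive at $t=-1$, and at least $2$ at $t=N$.

*The random trajectory.* Set
$$z_0=z_0^\circ,\qquad w_t=\langle P_{H_t}(z_t)\rangle,\qquad z_{t+1}=(1-w_t)z_t .$$
We claim that w.h.p.
$$|w_t-w^\circ|\le\frac{\sqrt M}{n\eta_t}\qquad(0\le t\le N-1).\tag{6.4}$$
The right side is at most $\theta_*/\sqrt M$. Stop at the first violation. If (6.4) holds before time $t\le N$, then (6.3) gives
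$$|\log(z_t/z_t^\circ)|\le C\sum_{j<t}\frac{\sqrt M}{n\eta_j}\le\frac C{\sqrt M}\min(t\theta_*,\ \eta\log n).$$
Thus $\arg z_t\asymp\eta_t$ and $\sin\arg z_t\asymp\sin\eta_t$. Also $|\arg(1-w_{t-1})|\le C\theta_*$.

Since $n\eta_t\eta_{t-1}\ge M$, Lemma 5 applies conditionally at step $t$, with $\zeta=z_{t-1}$. For $t\le N-1$, part (c) applies with
$$d\le\frac{C\theta_*}{\sin\eta_t}\le C\Big(\frac1t+\frac1{N-t}\Big).$$
These bounds sum to $O(\log n)$. Applying (M) to all rows of the first $t$ factors gives $w_t-w^\circ\prec(n\eta_t)^{-1}$, with a power of $\ell$ that does not depend on $C_2$. For large $C_2$ this proves (6.4).

*The last two steps.* Lemma 5(b) at step $N-1$ gives
$$u^*P_\Sigma(z_{N-1})u=w^\circ+O(\theta_*)+O_\prec(n^{-1/2}).$$
Its imaginary part is $O(\eta_{N-1})$, because $n\eta_{N-1}^2\ge M$. So Lemma 5(a) and (b) apply at step $N$, where $\psi\le C(\theta_*+n^{-1/2})$. They give
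$$\langle G'(z_N)\rangle-\frac{w^\circ}{b^\circ}\prec\theta_*,\qquad u^*G'(z_N)u-\frac{w^\circ}{b^\circ}\prec\theta_*+n^{-1/2}.$$
Here $\operatorname{Im}(w^\circ/b^\circ)\le C\theta_*$. With $z'=z_N$, the factor in (6.1) is at most $C\eta/\nu$. Since $\eta\theta_*=M/n$ and $\eta n^{-1/2}\le\sqrt{MN}/n$, the proposition follows from (6.1) and (6.2).

**Case 2: $N>n/M$.** Apply (5.5), with $\delta/2$, to $H_{N-2}$. Apart from $O_\prec(1)$ indices, its $k$-th eigenvalue is at least $ne^x$ when $k<nw(x)$, and at most $e^x/n$ when $k>nw(x)$. Start the random trajectory at $z_{N-2}=ie^x$. Then $w_{N-2}=w(x)+O_\prec(1/n)$.

Lemma 5(b) and (c) give
$$w_{N-1}=w(x)+O_\prec(1/n),\qquad u^*P_\Sigma(z_{N-1})u=w(x)+O_\prec(n^{-1/2}).$$
One more step gives
$$\operatorname{Im}\langle G'(z_N)\rangle\prec\frac1n,\qquad u^*G'(z_N)u-\frac{w(x)}{1-w(x)}\prec n^{-1/2}.$$
We have $|z_N|\asymp e^x$ and $\arg z_N=\pi/2+o(1)$, so the factor in (6.1) is at most $C/\nu$. Since $n\le MN$, the proposition follows. ∎

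## 7. Proofs of Theorem 1 and Corollary 3

Note that $s$ is Lipschitz with constant $|\kappa|/n$.

**Very long products.** Suppose $N\ge n^{21/20}$. Apply Theorem 2(a) to both products, with $\ell$ a small power of $n$. Under any coupling, with the required probability,
$$\log\lambda_k=\log\tilde\lambda_k-s(\log\tilde\lambda_k)+O(n^{-1/50}N/n)\qquad(k\le(1-\delta/2)n).$$
All other points lie below the thresholds in question. This proves Theorem 1 in this range.

From now on $N\le n^{21/20}$, so that $N\le m^{21/20}$.

**Step 1: a smoothed counting function.** Put $\nu=m^{9/10}/n$ and $\omega_0=m^{19/20}/n$. Define
$$\Theta(y)=\frac{\arg(1-e^{y-i\nu})}{\pi-\nu}\in(0,1),\qquad L(B,x)=\sum_k\Theta(\log\lambda_k-x).$$
Then $\Theta(y)+\Theta(-y)=1$, and $\Theta(-y)\le C\nu/(e^y-1)$ for $y>0$. We claim that for $x\ge N\log(\delta/2)$, w.h.p.,
$$\mathcal N(x+\omega_0)-\tfrac14\le L(B,x)\le\mathcal N(x-\omega_0)+\tfrac14,\tag{7.1}$$
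and likewise for $\tilde B$.

Let $|x'-x|\le2\log n$ and $z'=e^{x'+im/n}$. Let $A'$ be $A_N$ with one row deleted. Proposition 7 and $\|A'\|\le C$ give
$$\operatorname{Tr}\operatorname{Im}\big(A'G'(z')A'^*\big)\prec n/m .$$
Each eigenvalue of $A'\Sigma A'^*$ whose logarithm is within $m/n$ of $x'$ contributes at least $cn/m$ to this trace. By interlacing, that interval contains $O_\prec(1)$ of the points $\log\lambda_k$. Summing over such intervals, and bounding the more distant points trivially, we get
$$\sum_{|\log\lambda_k-x|\ge\omega_0}\Theta\big(-|\log\lambda_k-x|\big)\prec\frac\nu{\omega_0}+\frac{n\nu}m+\frac1n\le3m^{-1/20}.$$
Since $m\ge(\log n)^C$, this proves (7.1).

**Step 2: replacing the leftmost factor.** Put $s_\alpha=s(x_\alpha)$ and $\rho_\alpha=e^{-\kappa w(x_\alpha)/n}=e^{-s_\alpha/N}$. Let $y_\alpha=x_\alpha+O(N/n)$, so that $w(y_\alpha)=w(x_\alpha)+O(1/n)$. Let $X$ be as in Proposition 7 and $F$ as in Lemma 6. Let $A$ and $\tilde A$ be copies of $A_1$ and $\tilde A_1$, independent of $X$. We claim that
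$$\Big|\mathbb EF\big((L(AX,y_\alpha))_\alpha\big)-\mathbb EF\big((L(\tilde AX,y_\alpha+s_\alpha/N))_\alpha\big)\Big|\le\frac{\ell^C\sqrt N}{(n\nu)^2}.\tag{7.2}$$

Let $z=e^{y+i\nu}$. Restoring a deleted row $a^*$ multiplies $\det(1-X^*A^*AX/z)$ by $1+a^*G'(z)a$, which lies in the upper half-plane. Scaling the row continuously from zero shows that
$$L(AX,y)=L'+\frac{\arg(1+a^*G'(z)a)}{\pi-\nu},$$
where $L'$ does not depend on $a$.

Replace the rows of $A$ in turn by Gaussian rows. In the $\alpha$-th argument of $F$, multiply the new rows by $\sqrt{\rho_\alpha}$. Every intermediate matrix is admissible. Condition on everything except the current row, and write
$$G'(e^{y_\alpha+i\nu})=g_\alpha+T_\alpha+iS_\alpha,\qquad w_\alpha=w(x_\alpha).$$
Apply Proposition 7 to the vectors in $\mathcal U$. It shows that w.h.p. the hypotheses of Lemma 6 hold, with
$$\langle S_\alpha\rangle\le\frac{\ell^C}{n\nu},\qquad\Psi=\frac{\ell^C\sqrt N}{n\nu}\in[n^{-1/2},m^{-1/3}].$$
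Also $e^{-c/\Psi}\le n^{-10}$. So each row costs at most $\ell^C\sqrt N/(n(n\nu)^2)$. Summing over the rows proves (7.2), because $L(\sqrt{\rho_\alpha}\,\tilde AX,y)=L(\tilde AX,y+s_\alpha/N)$.

**Step 3: moving the Gaussian factor.** The singular values of $\tilde AX$ and $X\tilde A$ have the same law. Indeed, condition on $X$. By the two-sided invariance of $\tilde A$ we may take $X$ to be nonnegative and diagonal. Then $(\tilde AX)^*=X\tilde A^*$ has the law of $X\tilde A$.

Define
$$B^{(t)}=A_t\cdots A_1\tilde A_1\cdots\tilde A_{N-t},\qquad\Phi_t=\mathbb EF\big((L(B^{(t)},x_\alpha-ts_\alpha/N))_\alpha\big).$$
Apply (7.2) to the leftmost factor $A_t$, and move the new Gaussian factor to the right end. The result is $\Phi_{t-1}$. Summing over $t$ gives
$$|\Phi_N-\Phi_0|\le\ell^CN^{3/2}m^{-9/5}\le\ell^Cm^{-9/40}\le m^{-1/5}.\tag{7.3}$$

**Step 4: the coupling.** For every closed subset of $\mathbb R^r$ there is a function $F$ with values in $[0,1]$ that equals $1$ on the set, vanishes outside its $1/4$-neighbourhood, and has $C^8$ norm bounded in terms of $r$ alone. By (7.3) and Strassen's theorem, we can couple $B$ and $\tilde B$ so that
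$$\max_\alpha\big|L(B,x_\alpha-s(x_\alpha))-L(\tilde B,x_\alpha)\big|\le\tfrac14$$
with probability at least $1-m^{-1/5}$.

Use this for the $2r$ points $x_\alpha^\pm=x_\alpha\pm2\omega_0$. Together with (7.1), it gives
$$\mathcal N(x_\alpha-s(x_\alpha))\le L\big(B,x_\alpha^--s(x_\alpha^-)\big)+\tfrac14\le L(\tilde B,x_\alpha^-)+\tfrac12\le\tilde{\mathcal N}(x_\alpha-3\omega_0)+\tfrac34 .$$
Both counts are integers, so the $3/4$ can be dropped. The lower bound follows in the same way from $x_\alpha^+$. Since $3\omega_0\le m^{-c}N/n$, Theorem 1 is proved. ∎

**Proof of Corollary 3.** Apply Theorem 1 at finitely many points $x=x_n+uh_n$. We have $\omega=o(h_n)$ and $x-s(x)=x_n-s(x_n)+(u+o(1))h_n$. Hence the joint counts in intervals whose endpoints are continuity points have the same limits in both models. So do the probabilities of the events $\{\log\lambda_k\le x\}=\{\mathcal N(x)<k\}$.

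Items 1 and 2 now follow from the Gaussian results of [LWW], since $s(x)=0$ for $x\ge0$. For item 3, the same argument applies when $N\le n^{1+c}$, because then $\omega=o(\sqrt{N/n})$. Theorem 2(b) covers the remaining range. ∎
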